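\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\KS}{KS}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Sp}{Sp}

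\title[Lagrangian subvarieties of abelian varieties]{Lagrangian subvarieties of abelian varieties \\ and the Kuga--Satake construction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Amerik and Campana asked whether a simple abelian variety of dimension at least six can contain a Lagrangian submanifold. We show that it contains no Lagrangian subvariety, smooth or not, unless it is a factor of a Kuga--Satake variety and its dimension is a power of two. In dimensions four and six we determine exactly which abelian varieties contain one. In particular, every abelian fourfold of Weil type with discriminant one does.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An irreducible subvariety $L$ of a complex abelian variety $A$ is \emph{Lagrangian} if $\dim A=2\dim L$ and some holomorphic symplectic form on $A$ vanishes on the smooth locus of $L$. There are two obvious kinds of examples: abelian subvarieties of half the dimension, and curves in abelian surfaces. One can also take products of these and apply isogenies.

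Other examples are hard to find. Bogomolov and Tschinkel constructed Lagrangian surfaces in products of abelian surfaces from correspondences between Kummer surfaces \cite{BT}. Bastianelli, Pirola and Stoppino obtained further ones as Galois closures of triple covers \cite{BPS}. In a \emph{simple} abelian variety of dimension greater than two, the only examples known to us are the surfaces of Schoen \cite{Sch,CMR}. They lie in abelian fourfolds of Weil type for the field $\Q(\sqrt{-3})$; see \cite[\S 6]{vG22}.

In the other direction, Amerik and Campana proved that a Hodge-general abelian variety of dimension greater than two has no Lagrangian subvariety \cite[Corollary 5.5]{AC}. They posed the problem of finding Lagrangian submanifolds, if there are any, in simple abelian varieties of dimension at least six \cite[Problem 5.1]{AC}. They also asked which powers and products of simple, or Hodge-general, abelian varieties contain Lagrangian subvarieties \cite[\S 5.2]{AC}.

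Our first result answers their problem, in the negative, in every dimension which is not a power of two.

\begin{theorem}[\ref{thm:powers}]\label{thm:A}
A simple abelian variety which contains a Lagrangian subvariety is of Kuga--Satake type, and its dimension is a power of two.
\end{theorem}

Here \emph{Kuga--Satake type} means that $H^1(A,\Q)$ is a module over the even Clifford algebra of a polarized Hodge structure of K3 type, with the induced Hodge structure (Definition~\ref{def:KS}). Theorem~\ref{thm:A} is a special case of a structure theorem valid for every abelian variety.

\begin{theorem}[\ref{thm:structure}]\label{thm:B}
Let $L\subset A$ be a Lagrangian subvariety. Then a translate of $L$ is the image of $B\times\{0\}\times L_1\times\dots\times L_r$ under an isogeny
\[
B\times B'\times A_1\times\dots\times A_r\longrightarrow A ,
\]
where $\dim B=\dim B'$, each $A_i$ is of Kuga--Satake type, and $L_i$ is a Lagrangian subvariety generating $A_i$.
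\end{theorem}

In dimension four we prove the converse, and so obtain a complete classification.

\begin{theorem}[\ref{thm:four}]\label{thm:C}
An abelian fourfold contains a Lagrangian surface if and only if it is isogenous to a product of two abelian surfaces, or is of Weil type with discriminant one.
\end{theorem}

Recall that a fourfold $A$ is of \emph{Weil type} if $\End(A)\otimes\Q$ contains an imaginary quadratic field which acts on the tangent space through each of its two complex embeddings twice. It has \emph{discriminant one} if some compatible polarization gives a Hermitian form on $H_1(A,\Q)$ whose determinant is a norm from this field. There is a four-dimensional family of these for each field, and its very general member is simple. Thus Theorem~\ref{thm:C} extends Schoen's existence result from $\Q(\sqrt{-3})$ to all imaginary quadratic fields, and shows that no other simple fourfold occurs.

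The same results classify the sixfolds which contain a Lagrangian subvariety (Corollary~\ref{cor:six}). They answer the questions of \cite[\S 5.2]{AC} completely for products of Hodge-general abelian varieties (Corollary~\ref{cor:general}), and for powers of any simple abelian variety whose dimension is not one of $8,16,32,\dots$ (Theorem~\ref{thm:powers}).

\begin{remark}
Two things are left open. We do not know whether simple abelian varieties of Kuga--Satake type of dimension $8,16,32,\dots$ contain Lagrangian subvarieties. By Theorem~\ref{thm:A}, they are all that remains of \cite[Problem 5.1]{AC}. Also, we do not claim that the surfaces constructed for Theorem~\ref{thm:C} are smooth.
\end{remark}

\begin{remark}
On a very general fourfold of Weil type, the Hodge classes of degree four are spanned by the Weil classes and the square $\theta^2$ of the polarization. The class of a Lagrangian surface is killed by a symplectic form, whereas $\theta^2$ is not, by hard Lefschetz. So our surfaces have a nonzero Weil component. The algebraicity of these Weil classes is a theorem of Markman \cite{Mar23}. Floccari and Fu \cite{FF} gave another proof using O'Grady's sixfolds (see also \cite{vGR}), and we rely on the relation they established between these sixfolds and Weil fourfolds.
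\end{remark}

We now outline the proofs. In Section~\ref{sec:split} we study the constant endomorphisms which preserve all tangent spaces of $L$. Nilpotent ones force $L$ to be fibred in abelian subvarieties, and idempotent ones force $L$ to be a product. This reduces Theorem~\ref{thm:B} to the case where only one holomorphic $2$-form, up to scale, vanishes on $L$.

In Section~\ref{sec:clifford} we consider the space $N$ of classes in $H^2(A,\Q)$ which annihilate $[L]$. Since $[L]$ lies in the middle degree, a Lefschetz operator which kills it is accompanied by a dual operator which also kills it. This makes $N$ closed under the operation $(t,s)\mapsto ts^{-1}t$. Such Jordan structures are familiar from the work of Looijenga and Lunts \cite{LL}. Because $h^{2,0}(N)=1$, the closure property turns into Clifford relations. The sign of the resulting quadratic form is determined by Wirtinger's inequality, following Verbitsky's argument for trianalytic subvarieties \cite{Ver95}.

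The existence statement is proved in Section~\ref{sec:OG6}. By \cite{FF}, a Weil fourfold of discriminant one is isogenous to a fourfold $B$ such that $B/{\pm1}$ is the base of a ruled divisor $E$ in a hyperk\"ahler sixfold $X$. This divisor contains Lagrangian quadric threefolds, but these lie over points of $B/{\pm1}$. We move one of them by a monodromy operator which comes from Pell's equation, and obtain a Lagrangian cycle in $X$ whose trace on $E$ projects onto a surface. When Pell's equation has no nontrivial solution, the fibre of a Lagrangian fibration takes the place of the quadric. Deforming a subvariety along a Hodge locus and then specializing is a standard way to produce rational curves on hyperk\"ahler manifolds, as in \cite{CMP}. For Lagrangians it rests on Voisin's deformation theorem \cite{Voi}.

Section~\ref{sec:class} deduces the classification results. The appendices state the facts we quote about Clifford algebras and hyperk\"ahler manifolds.

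\vspace{2mm}\noindent{\bf Notation and conventions.} All varieties are complex, and subvarieties are closed and irreducible. We write $A\sim A'$ for isogenous abelian varieties. We put $V=\Lie A$ and regard each tangent space $T_xL$, for $x\in L_\reg$, as a subspace of $V$. Classes in $H^*(A,\C)$ are identified with translation-invariant forms.

Containing a Lagrangian subvariety is invariant under isogeny. If $\dim B=\dim B'$, then $B\times\{0\}$ is Lagrangian in $B\times B'$, for the symplectic form defined by any perfect pairing between $\Lie B$ and $\Lie B'$.

\section{Splitting Lagrangian subvarieties}\label{sec:split}

Throughout this section and the next, $A$ has dimension $2n>0$ and $L\subset A$ is Lagrangian for a symplectic form $\sigma$. We translate so that $0\in L$.

\subsection{The linear part}

Let $C\subset A$ be the abelian subvariety generated by $L$, and let $B$ be the identity component of the stabilizer $\{a\in A: L+a=L\}$. Then
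\begin{equation}\label{eq:span}
\Lie C=\sum_{x\in L_\reg}T_xL,\qquad \Lie B=\bigcap_{x\in L_\reg}T_xL .
\end{equation}
Indeed, the sum map $L^k\to C$ is surjective for large $k$, so an invariant $1$-form which vanishes on $L_\reg$ vanishes on $C$. Likewise, the flow of an invariant vector field tangent to $L_\reg$ preserves $L$. By the identity principle, \eqref{eq:span} remains true when $L_\reg$ is replaced by a nonempty open subset in the classical topology.

Each $T_xL$ is its own $\sigma$-orthogonal, so \eqref{eq:span} gives
\begin{equation}\label{eq:perp}
\Lie B=(\Lie C)^\perp .
\end{equation}

\begin{definition}
We call $L$ \emph{spanning} if it generates $A$. By \eqref{eq:perp}, this holds if and only if its stabilizer is finite.
\end{definition}

The following reduction is the Lagrangian form of Ueno's fibration \cite[Theorem 10.9]{Uen}. For smooth $L$ it is contained in \cite[Theorem 1.11]{AC}.

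\begin{lemma}\label{lem:linear}
There are abelian subvarieties $B',A'\subset A$ such that $B\times B'\times A'\to A$ is an isogeny, $\dim B'=\dim B$, and $\sigma|_{A'}$ is symplectic. Moreover $L=B+L'$ for a spanning Lagrangian subvariety $L'\subset A'$.
\end{lemma}

\begin{proof}
Let $B'$ be a complement to $C$ in $A$, and $A'$ a complement to $B$ in $C$. By \eqref{eq:perp}, $\dim B'=\dim B$ and $\sigma$ induces a symplectic form on $C/B$. The subvariety $L/B$ is isotropic, has half the dimension of $C/B$, and generates it. Take for $L'$ a component through $0$ of its preimage under the isogeny $A'\to C/B$.
\end{proof}

\subsection{Endomorphisms preserving the tangent spaces}

From now on $L$ is spanning. Consider the algebra
\[
\cE(L)=\{J\in\End_\C(V): J(T_xL)\subset T_xL\text{ for all }x\in L_\reg\}.
\]

\begin{lemma}\label{lem:nilp}
If $J\in\cE(L)$ and $J^2=0$, then $J=0$.
\end{lemma}

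\begin{proof}
Suppose $J\ne0$. Since the tangent spaces span $V$, the subspaces $\cD_x=J(T_xL)$ form a subbundle $\cD\subset TL$ of positive rank over a dense open set $U\subset L_\reg$. Regard local vector fields $u,v$ on $U$ as $V$-valued functions, so that $\partial_uv-\partial_vu=[u,v]$. Then
\[
\partial_{Ju}(Jv)=J\,\partial_{Ju}v=J[Ju,v]+J^2\partial_vu=J[Ju,v]
\]
is again a section of $\cD$. It follows that $\cD$ is integrable, and that $\cD_x\subset V$ is constant along each leaf. So the leaves are open pieces of affine subspaces, and by analytic continuation $x+\exp(\cD_x)\subset L$ for each $x\in U$.

The Zariski closure of the subgroup $\exp(\cD_x)$ is a nonzero abelian subvariety $B_x$, and $x+B_x\subset L$. There are only countably many abelian subvarieties of $A$, and for each of them the condition $x+B''\subset L$ on $x$ is Zariski closed. Hence $L+B''=L$ for some $B''\neq0$. This contradicts the finiteness of the stabilizer.
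\end{proof}

\begin{lemma}\label{lem:idem}
Suppose $\cE(L)$ contains an idempotent $e\ne0,1$. Then there are nonzero abelian subvarieties $A_1,A_2$ such that $A_1\times A_2\to A$ is an isogeny and each $\sigma|_{A_i}$ is symplectic. Moreover a translate of $L$ equals $L_1+L_2$, for spanning Lagrangian subvarieties $L_i\subset A_i$.
\end{lemma}

\begin{proof}
Put $V_1=eV$ and $V_2=(1-e)V$. Translate so that $0\in L_\reg$, and identify $A$ with $V$ near $0$. Every $T_xL$ is the direct sum of its intersections with $V_1$ and $V_2$. So the projections $L\to V_i$ have constant ranks near $0$, and these ranks add up to $n$. Their images are connected germs of submanifolds $M_i\subset V_i$, and near $0$ we have $L=M_1+M_2$. By \eqref{eq:span},
\[
\bigcap_{w\in M_i}T_wM_i=0,\qquad \sum_{w\in M_i}T_wM_i=V_i .
\]

Let $L_i$ be the Zariski closure of $M_i$ in $A$. It is irreducible. Passing to the closure in one variable at a time gives $L_1+L_2\subset L$, and hence $L_1+L_2=L$.

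Choose $z\in M_1$ which is a smooth point of $L_1$. For every $w\in M_2$ we have $L_1+w\subset L$, so $T_zL_1\subset T_zM_1\oplus T_wM_2$. Intersecting over $w$ gives $T_zL_1=T_zM_1$. Thus $L_1$ coincides with $M_1$ near $z$. By \eqref{eq:span}, the abelian subvariety $A_1$ generated by $L_1$ has Lie algebra contained in $V_1$. The same holds for $L_2$ and the subvariety $A_2$ which it generates. Since $A_1+A_2=A$, we get $\Lie A_i=V_i$.

Finally, $\sigma(T_zM_1,T_wM_2)=0$ for all $z,w$, so $V_1$ and $V_2$ are $\sigma$-orthogonal. Hence $\sigma|_{A_i}$ is symplectic. The $L_i$ are isotropic and their dimensions add up to $n$, so both are Lagrangian.
\end{proof}

\begin{definition}
A spanning Lagrangian subvariety $L$ is \emph{indecomposable} if $\cE(L)=\C$.
\end{definition}

\begin{proposition}\label{prop:split}
A translate of any spanning Lagrangian $L\subset A$ is the image of $L_1\times\dots\times L_r$ under an isogeny $A_1\times\dots\times A_r\to A$, where each $L_i\subset A_i$ is indecomposable.
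\end{proposition}

\begin{proof}
If $J\in\cE(L)$ is not a scalar, then $\C[J]$ contains either a nonzero element of square zero or a nontrivial idempotent. Lemma~\ref{lem:nilp} excludes the first case. Apply Lemma~\ref{lem:idem} and induct on the dimension.
\end{proof}

\section{The annihilator of a Lagrangian class}\label{sec:clifford}

\subsection{Kuga--Satake type}

By a \emph{polarized Hodge structure of K3 type} we mean a rational Hodge structure $T$ of weight two with $T_\C=\C\sigma\oplus T^{1,1}\oplus\C\bar\sigma$, together with a rational quadratic form $Q$. We require that $Q(\sigma)=0$, that $Q(\sigma,\bar\sigma)>0$, and that $T^{1,1}$ is orthogonal to $\sigma$ and has negative definite real part. We write $C^+(T)$ for the even Clifford algebra, with the convention $t\cdot t=Q(t)$.

For a suitable scaling of $\sigma$, the elements $\sigma\cdot\bar\sigma$ and $\bar\sigma\cdot\sigma$ are complementary idempotents. So every finite-dimensional left $C^+(T)$-module $W$ has a Hodge structure of weight one, with
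\begin{equation}\label{eq:KS}
W^{1,0}=\sigma\cdot\bar\sigma\cdot W_\C ,
\end{equation}
and its submodules are Hodge substructures. For $W=C^+(T)$ this is the first cohomology of the Kuga--Satake variety $\KS(T)$; see \cite{vG00}.

\begin{definition}\label{def:KS}
An abelian variety $A$ is \emph{of Kuga--Satake type} if, for some $T$ as above, $H^1(A,\Q)$ is a $C^+(T)$-module whose Hodge structure is given by \eqref{eq:KS}.
\end{definition}

As $C^+(T)$ is semisimple, such an $A$ is isogenous to a factor of a power of $\KS(T)$.

\subsection{Clifford relations}

Let $L\subset A$ be indecomposable. Put $W=H^1(A,\Q)$, so that $\dim W=4n$ and $H^*(A,\Q)=\bigwedge^*W$. Define the Hodge substructure
\[
N=\{t\in H^2(A,\Q): t\wedge[L]=0\}.
\]

\begin{lemma}\label{lem:20}
We have $N^{2,0}=\C\sigma$.
\end{lemma}

\begin{proof}
Clearly $\sigma\in N^{2,0}$, and for $n=1$ there is nothing more to prove. Let $n\geq2$ and $\sigma'\in N^{2,0}$. For a K\"ahler form $\kappa$ we have $\int_L\sigma'\wedge\bar\sigma'\wedge\kappa^{n-2}=0$, so $\sigma'$ vanishes on $L_\reg$. Write $\sigma'(u,v)=\sigma(Ju,v)$. Then $J(T_xL)\subset(T_xL)^\perp=T_xL$, so $J\in\cE(L)=\C$.
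\end{proof}

We view $t\in\bigwedge^2W_\C$ as the skew map $W_\C^*\to W_\C$ given by contraction. If $s$ is invertible as such a map, then $ts^{-1}\in\End(W_\C)$. For $y\in\End(W_\C)$, let $D_y$ be its extension to a derivation of $\bigwedge^*W_\C$.

\begin{lemma}\label{lem:jordan}
Let $s,t\in N_\C$ with $s$ invertible, and put $y=ts^{-1}$. Then
\[
D_y[L]=\tfrac12\tr(y)\,[L]\qquad\text{and}\qquad ts^{-1}t\in N_\C .
\]
\end{lemma}

\begin{proof}
Let $\mathsf L_t$ be multiplication by $t$. Let $\Lambda_s$ be contraction with the bivector inverse to $s$, normalized so that $\Lambda_s(s)=2n$. Then
\begin{equation}\label{eq:comm}
[\mathsf L_t,\Lambda_s]=D_{ts^{-1}}-\tfrac12\tr(ts^{-1}).
\end{equation}
To check this, take $t=a\wedge b$ and write $\langle a,b\rangle=\Lambda_s(a\wedge b)$. The commutator is the scalar $-\langle a,b\rangle$ plus the derivation extending $w\mapsto\langle a,w\rangle b-\langle b,w\rangle a$. This endomorphism is $ts^{-1}$, and its trace is $2\langle a,b\rangle$.

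For $t=s$, the right side of \eqref{eq:comm} acts on $\bigwedge^kW_\C$ by $k-2n$. So $\mathsf L_s$ and $\Lambda_s$ generate an action of $\mathfrak{sl}_2$ in which $[L]$ has weight zero. Since $\mathsf L_s[L]=0$, we also have $\Lambda_s[L]=0$. Now \eqref{eq:comm} gives the first assertion.

Applying $D_y$ to the equation $t\wedge[L]=0$, we obtain $(D_yt)\wedge[L]=0$. As a skew map, $D_yt=yt+ty^{T}=2ts^{-1}t$.
\end{proof}

\begin{proposition}\label{prop:clifford}
There is a rational quadratic form $Q$ on $N$ with $Q(\sigma)=0$, $Q(\sigma,\bar\sigma)>0$ and $Q(\sigma,N^{1,1})=0$, and a homomorphism $\rho:C^+(N,Q)\to\End(W)$, such that
\begin{equation}\label{eq:rho}
\rho(t\cdot u)=Q(u)\,tu^{-1}\qquad\text{for all }t,u\in N_\C\text{ with }Q(u)\neq0 .
\end{equation}
Moreover $W^{1,0}=\rho(\sigma\cdot\bar\sigma)W_\C$.
\end{proposition}

\begin{proof}
The class $s=\sigma+\bar\sigma\in N_\R$ is invertible. The endomorphisms $e=\sigma s^{-1}$ and $\bar e=\bar\sigma s^{-1}$ are the projectors onto $W^{1,0}$ and $W^{0,1}$. For $\eta\in N^{1,1}$, the endomorphism $x=\eta s^{-1}$ exchanges $W^{1,0}$ and $W^{0,1}$. By Lemmas~\ref{lem:20} and~\ref{lem:jordan},
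\[
x^2\in N_\C\,s^{-1}=\C e\oplus\C\bar e\oplus N^{1,1}s^{-1}.
\]
Since $x^2$ preserves $W^{1,0}$ and $W^{0,1}$, we have $x^2=\alpha e+\beta\bar e$. Since $x^2$ commutes with $x$, we have $\alpha=\beta$. So $x^2$ is a scalar.

Put $f=i(\sigma-\bar\sigma)$ and $I=fs^{-1}=i(e-\bar e)$. Then $I^2=-1$, and $I$ anticommutes with each $x$ as above. Hence we may define a real quadratic form on $N_0=\C f\oplus N^{1,1}$ by
\[
(ts^{-1})^2=-Q(t).
\]
Extend it to $N_\C=\C s\oplus N_0$ by $Q(\lambda s+t)=\lambda^2+Q(t)$. Then $s$ and $f$ are orthonormal, and orthogonal to $N^{1,1}$. This gives the stated values of $Q$ on $\sigma$.

By Fact~(A1) of Appendix~\ref{app:cliff}, there is a homomorphism $\rho:C^+(N_\C,Q)\to\End(W_\C)$ with $\rho(t\cdot s)=ts^{-1}$ for all $t$. If $Q(u)\ne0$, then $u\cdot s$ is a unit, so $u$ is an invertible skew map. The identity $t\cdot u=Q(u)\,(t\cdot s)(u\cdot s)^{-1}$ then gives \eqref{eq:rho}. Also $\rho(\sigma\cdot\bar\sigma)=\rho(\sigma\cdot s)=e$.

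It remains to make $Q$ and $\rho$ rational. Choose a rational class $u\in N$ with $Q(u)>0$. Multiplying $\sigma$ by a positive real number rescales $Q$, so we may assume $Q(u)=1$. For $t\in N$, the rational endomorphism $y=tu^{-1}=\rho(t\cdot u)$ satisfies
\[
y^2-2Q(t,u)\,y+Q(t)=0 .
\]
If $t\notin\Q u$, then $y$ is not a scalar. So this is its minimal polynomial, and $Q(t)\in\Q$. Thus $Q$ is rational. So is $\rho$, because the elements $t\cdot u$ generate $C^+(N,Q)$.
\end{proof}

\subsection{The signature}

\begin{lemma}\label{lem:sign}
We have $Q(\eta)\le0$ for every real class $\eta\in N^{1,1}$.
\end{lemma}

\begin{proof}
Otherwise we may assume $Q(\eta)=1$. In the notation above, $I$ and $x=\eta s^{-1}$ are then anticommuting complex structures on $W_\R$. They are traceless, so $D_I$ and $D_x$ kill $[L]$ by Lemma~\ref{lem:jordan}. Hence the group $\Sp(1)$ generated by their exponentials fixes $[L]$. It also acts trivially on $H^{4n}(A,\R)$.

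On $V=W_\R^*$, the transpose of $I$ is the complex structure of $A$. Let $J$ be the transpose of $x$. Choose an $\Sp(1)$-invariant inner product on $V$, and let $\kappa_I,\kappa_J$ be its K\"ahler forms for these two complex structures. They lie in one $\Sp(1)$-orbit, so
\[
\int_L\kappa_J^n=\int_L\kappa_I^n=n!\operatorname{vol}(L).
\]
By the equality case of Wirtinger's inequality, every $T_xL$ is $J$-invariant.

But $J$ is conjugate-linear, so it acts antiholomorphically on the complex Grassmannian of $V$. The Gauss map $x\mapsto T_xL$ is therefore both holomorphic and antiholomorphic, and hence constant. This is impossible, since the tangent spaces span $V$.
\end{proof}

\begin{theorem}\label{thm:indec}
An abelian variety containing an indecomposable Lagrangian subvariety is of Kuga--Satake type.
\end{theorem}

\begin{proof}
The radical of $Q$ is rational and lies in $N^{1,1}$, so it is a Hodge substructure of $N$. Since $N$ is polarizable, the radical has a complementary Hodge substructure $T$, and necessarily $\sigma\in T_\C$. The form $Q$ is nondegenerate on $T$. By Lemma~\ref{lem:sign}, it is negative definite on the real part of $T^{1,1}$. So $(T,Q)$ is a polarized Hodge structure of K3 type. Now restrict $\rho$ to $C^+(T)$.
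\end{proof}

\begin{theorem}\label{thm:structure}
Let $L\subset A$ be any Lagrangian subvariety. A translate of $L$ is the image of $B\times\{0\}\times L_1\times\dots\times L_r$ under an isogeny $B\times B'\times A_1\times\dots\times A_r\to A$. Here $\dim B=\dim B'$, each $A_i$ is of Kuga--Satake type, and $L_i\subset A_i$ is a spanning Lagrangian subvariety.
\end{theorem}

\begin{proof}
Combine Lemma~\ref{lem:linear}, Proposition~\ref{prop:split} and Theorem~\ref{thm:indec}.
\end{proof}

\section{Lagrangian surfaces from O'Grady sixfolds}\label{sec:OG6}

In this section we construct Lagrangian surfaces in Weil fourfolds of discriminant one. We use the notation and the Facts (B1)--(B5) of Appendix~\ref{app:HK}.

\subsection{Specializing Lagrangian cycles}

Let $X$ be a hyperk\"ahler manifold of dimension $2n\geq4$, with Beauville--Bogomolov form $q$, and let $0\ne\ell\in\NS(X)_\Q$. We take a representative of $\Def(X)$ small enough that $\Def(X,\ell)$ is connected and that the fibres $X_t$ carry K\"ahler forms varying continuously with $t$.

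\begin{lemma}\label{lem:special}
Suppose that, for some $t\in\Def(X,\ell)$ with $\NS(X_t)_\Q=\Q\ell$, the manifold $X_t$ contains a connected compact Lagrangian submanifold. Then there are a constant $c\neq0$ and an effective cycle $Z$ on $X$, all of whose components are Lagrangian, such that
\begin{equation}\label{eq:form}
\int_Zx_1\cdots x_n=c\prod_{j=1}^nq(\ell,x_j)\qquad\text{for all }x_j\in H^2(X,\C).
\end{equation}
\end{lemma}

\begin{proof}
Let $M\subset X_t$ be the submanifold. The kernel of $H^2(X_t,\Q)\to H^2(M,\Q)$ contains the symplectic class after complexification, so its $q$-orthogonal lies in $\NS(X_t)_\Q=\Q\ell$. The kernel is a proper subspace, because $M$ is K\"ahler. So it equals $\ell^\perp$. It follows that $M$ satisfies \eqref{eq:form} for some $c\ne0$. By (B1), $M$ deforms to $X_u$ for all $u$ in a neighbourhood of $t$ in $\Def(X,\ell)$.

Consider the relative Barlet space, over $\Def(X,\ell)$, of effective cycles with the homology class of $M$. Their volumes are locally bounded on the base, so this space is proper over the base \cite{Fuj,Lie}. Its image is analytic by Remmert's theorem, and contains a nonempty open set. Hence the image contains $0$, and we obtain a cycle $Z$ on $X$ satisfying \eqref{eq:form}.

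Let $\sigma_X$ be the symplectic form and $\kappa$ a K\"ahler form. Since $q(\ell,\sigma_X)=0$, we have $\int_Z\sigma_X\bar\sigma_X\kappa^{n-2}=0$. So $\sigma_X$ vanishes on the smooth locus of each component of $Z$.
\end{proof}

\subsection{A cycle meeting the exceptional divisor}

Let $K$ be a projective singular OG6-variety. As in (B5), let $\pi:X\to K$ be its symplectic resolution, with exceptional divisor $E$ lying over $\Sigma=B_K/{\pm1}$. Let $h$ be the pullback to $X$ of an ample class on $K$. Then
\[
q(E)<0,\qquad q(h)>0,\qquad q(E,h)=0 .
\]

\begin{proposition}\label{prop:cycle}
There is a class $\ell=aE+bh$, with $a$ and $b$ both nonzero, which satisfies the hypothesis of Lemma~\ref{lem:special}.
\end{proposition}

\begin{proof}
Let $\Pi=\Q E\oplus\Q h$. There are two cases.

\emph{Case 1: $\Pi$ contains a nonzero isotropic vector $\ell$.} Both coefficients of $\ell$ are nonzero. Choose $t\in\Def(X,\ell)$ with $\NS(X_t)_\Q=\Q\ell$. The class of any curve in $X_t$ is a multiple of $q(\ell,-)$, which does not change sign on the positive cone. By (B3), the K\"ahler cone of $X_t$ is the whole positive cone. By (B2), any hyperk\"ahler manifold bimeromorphic to $X_t$ is then isomorphic to $X_t$. So (B4) gives a Lagrangian fibration on $X_t$, and we take a smooth fibre.

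\emph{Case 2: $\Pi$ is anisotropic.} By Pell's equation, the lattice $\Pi\cap H^2(X,\Z)$ has an isometry of infinite order. A suitable power of it lies in the identity component of $O(\Pi_\R)$ and acts trivially on the discriminant group. This power extends by the identity on $\Pi^\perp$ to an isometry $g$ of $H^2(X,\Z)$. By (B4), $g$ is a monodromy operator. After possibly replacing $g$ by its inverse, we have
\[
\ell:=g(E)=aE+bh\qquad\text{with }a,b>0 .
\]
Fix a K\"ahler class $\kappa$ on $X$. Then $q(E,\kappa)>0$ and $q(h,\kappa)>0$, and so $q(\ell,\kappa)>0$. Let $\kappa_u$ be K\"ahler classes on the $X_u$, varying continuously, with $\kappa_0=\kappa$.

Let $G\subset X$ be the fibre of $\pi$ over a singular point of $\Sigma$. It is a smooth quadric threefold, so it has no holomorphic $2$-forms and is Lagrangian. The kernel of $H^2(X,\Q)\to H^2(G,\Q)$ is $\pi^*H^2(K,\Q)=E^\perp$. By (B1), $G$ deforms to $X_{t'}$ for all $t'\in\Def(X,E)$ near $0$. Choose such a $t'$ with $\NS(X_{t'})_\Q=\Q E$ and $q(E,\kappa_{t'})>0$. The class of any curve in $X_{t'}$ is then a positive multiple of $q(E,-)$. By (B3), every class $x$ in the positive cone of $X_{t'}$ with $q(E,x)>0$ is K\"ahler.

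The isometry $g$ fixes the period of $X$. So, for $t'$ close enough to $0$, the local Torelli theorem gives a point $t\in\Def(X,\ell)$ close to $0$ whose period is $g$ applied to the period of $t'$. In particular $\NS(X_t)_\Q=\Q\ell$, and we may assume $q(\ell,\kappa_t)>0$. The map
\[
g:H^2(X_{t'},\Z)\longrightarrow H^2(X_t,\Z)
\]
is a parallel transport operator and a Hodge isometry. Hence $g^{-1}\kappa_t$ lies in the positive cone of $X_{t'}$. It is K\"ahler, since $q(E,g^{-1}\kappa_t)=q(\ell,\kappa_t)>0$. By (B2) we get $X_t\cong X_{t'}$. So $X_t$ contains a Lagrangian submanifold, namely the deformation of $G$.
\end{proof}

\subsection{Descent to the abelian fourfold}

\begin{theorem}\label{thm:exist}
Every abelian fourfold of Weil type with discriminant one contains a Lagrangian surface.
\end{theorem}

\begin{proof}
By (B5) we may assume that the fourfold is $B_K$, with $K$ as above. Let $\Sigma^\circ$ be the smooth locus of $\Sigma$, and $E^\circ=\pi^{-1}(\Sigma^\circ)$. Since $E^\circ\to\Sigma^\circ$ is a $\PP^1$-bundle, we have
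\[
\sigma_X|_{E^\circ}=\pi^*\tau
\]
for a holomorphic $2$-form $\tau$ on $\Sigma^\circ$. A symplectic form on a sixfold has rank four on any smooth hypersurface, so $\tau$ is symplectic. Its pullback to the complement of the $2$-torsion in $B_K$ extends by Hartogs' theorem. The extension is translation-invariant, so it is a symplectic form $\sigma$ on $B_K$.

Let $Z$ be the cycle given by Lemma~\ref{lem:special} and Proposition~\ref{prop:cycle}. Then
\[
\int_ZE\cdot h^2=c\,ab^2\,q(E)\,q(h)^2\ne0 .
\]
Choose a component $Z_1$ of $Z$ with $\int_{Z_1}E\cdot h^2\ne0$. We claim that $\dim\pi(Z_1\cap E)\ge2$. Otherwise two general very ample divisors on $K$, in a multiple of the chosen class, would have no common point on $\pi(Z_1\cap E)$. The intersection number would then vanish.

Let $Y$ be a component of $Z_1\cap E$ with $\dim\pi(Y)\ge2$. The form $\sigma_X$ vanishes on $Y_\reg$, even if $Y$ lies in the singular locus of $Z_1$. Indeed, $\sigma_X$ pulls back to zero on a resolution of $Z_1$, and some subvariety of that resolution dominates $Y$.

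The set $\Sigma\setminus\Sigma^\circ$ is finite, so $\pi(Y)$ meets $\Sigma^\circ$. By generic smoothness of $Y\to\pi(Y)$, the form $\tau$ vanishes on a dense open subset of $\pi(Y)$. Hence a component of the preimage of $\pi(Y)$ in $B_K$ is $\sigma$-isotropic and has dimension at least two. It is therefore a Lagrangian surface.
\end{proof}

\section{Classification}\label{sec:class}

\subsection{Dimensions four and six}

\begin{proposition}\label{prop:KSfour}
An abelian fourfold $A$ of Kuga--Satake type is isogenous to a product of two abelian surfaces, or is of Weil type with discriminant one.
\end{proposition}

\begin{proof}
Let $W=H^1(A,\Q)$ be a module over $C^+(T)$, and let $m=\dim T$. If $W$ is not simple, then by (A2) it is a sum of submodules which all have dimension $2$ or all have dimension $4$. In that case $A$ is isogenous to a product of two surfaces. So assume that $W$ is a simple module, of dimension $8$.

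Since $\dim C^+(T)=2^{m-1}$, we have $m\ge4$. If $m\ge7$, then $T_\R$ has a subspace of signature $(2,5)$, and (A3) would make $\dim W$ divisible by $16$. So $m\in\{4,5,6\}$.

The algebra $C^+(T)$ is simple in each case. For $m=5$ it is central simple. For $m=6$ its centre is an imaginary quadratic field, because $T$ has signature $(2,4)$. For $m=4$, a product of two four-dimensional algebras has no simple module of dimension $8$. Thus every $C^+(T)$-module is a sum of copies of $W$.

We claim that $T$ embeds in a polarized Hodge structure $T'$ of K3 type which has dimension $6$ and Witt index $2$, with complement of type $(1,1)$. Write $U$ for the hyperbolic plane. If $m=4$, we first add a summand $\langle-1\rangle$, which reduces the claim to the case $m=5$.

If $m=5$, Meyer's theorem gives $T=U\oplus T_3$, with $T_3$ of signature $(1,2)$. Choose $c>0$ represented by $T_3$, and put $T'=T\oplus\langle-c\rangle$.

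If $m=6$, write $T=U\oplus T_4$. Suppose that $T_4$ is anisotropic. By (A4), $C^+(T)=M_2(D)$ for a division algebra $D$ of dimension $8$ over $\Q$. Its simple module has dimension $16$, a contradiction. So we may take $T'=T$. This proves the claim.

By Lombardo's theorem (A5), $\KS(T')\sim B^4$ for a fourfold $B$ of Weil type with discriminant one. On the other hand, $C^+(T')$ is a $C^+(T)$-module, with the Hodge structure \eqref{eq:KS}. So $\KS(T')$ is isogenous to a power of $A$. Therefore $A\sim B$.
\end{proof}

\begin{theorem}\label{thm:four}
An abelian fourfold contains a Lagrangian surface if and only if it is isogenous to a product of two abelian surfaces, or is of Weil type with discriminant one.
\end{theorem}

\begin{proof}
The condition is sufficient, by Theorem~\ref{thm:exist} and the linear examples. Conversely, apply Theorem~\ref{thm:structure}, in which each $A_i$ has even dimension. If there is a single factor $A_1$ of dimension four, use Proposition~\ref{prop:KSfour}. In every other case the factors can be grouped into two abelian surfaces.
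\end{proof}

\begin{corollary}\label{cor:six}
An abelian sixfold contains a Lagrangian subvariety if and only if it contains an abelian threefold, or is isogenous to the product of an abelian surface and a fourfold as in Theorem~\ref{thm:four}.
\end{corollary}

\begin{proof}
Sufficiency is clear. For necessity, apply Theorem~\ref{thm:structure}. If $\dim B=3$ we are done. Suppose next that there is a single factor $A_1$ of dimension six. By (A2), the simple summands of its $12$-dimensional Clifford module all have dimension $2$ or all have dimension $4$. So $A_1$ is isogenous to a product of three surfaces.

In the remaining cases, either $B\times B'$ or one of the $A_i$ is a surface. The product of the other factors is then a fourfold containing a Lagrangian surface.
\end{proof}

\subsection{Powers and products}

An even power of an abelian variety always contains a linear Lagrangian subvariety. For odd powers we have the following result, which contains Theorem~\ref{thm:A}.

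\begin{theorem}\label{thm:powers}
Let $S$ be a simple abelian variety of dimension $g$, and let $d$ be odd. If $S^d$ contains a Lagrangian subvariety, then $S$ is of Kuga--Satake type and $g=2^k$ for some $k\ge1$.

For $g=2$, the variety $S^d$ always contains a Lagrangian subvariety. For $g=4$, it does so if and only if $S$ is of Weil type with discriminant one.
\end{theorem}

\begin{proof}
In Theorem~\ref{thm:structure}, $B$ and $B'$ are isogenous to the same power of $S$. So some $A_i$ is isogenous to an odd power of $S$. Decompose $H^1(A_i,\Q)$ into simple Clifford modules. As Hodge structures these are of the form $H^1(S,\Q)^{\oplus d_j}$, and some $d_j$ is odd. By (A2), $2gd_j$ is a power of two. Hence $d_j=1$, so $S$ is of Kuga--Satake type and $g$ is a power of two. Also $g\neq1$, since $gd$ is even.

If $S$ contains a Lagrangian subvariety, then so does $S^d=S\times S^{d-1}$. The last two assertions now follow from Theorem~\ref{thm:exist} and Proposition~\ref{prop:KSfour}.
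\end{proof}

An abelian variety of dimension $g$ is \emph{Hodge-general} if its Hodge group is $\Sp_{2g}$. Such a variety is simple.

\begin{corollary}\label{cor:general}
Let $S_1,\dots,S_p$ be Hodge-general abelian varieties, not necessarily distinct, of dimensions $g_1,\dots,g_p$. Then $S_1\times\dots\times S_p$ contains a Lagrangian subvariety if and only if there are $\epsilon_j\in\{-1,0,1\}$ with
\[
\sum_j\epsilon_jg_j=0,\qquad\text{and}\qquad\epsilon_j=0\ \text{ only if }\ g_j=2 .
\]
\end{corollary}

\begin{proof}
Given the $\epsilon_j$, take a curve in each factor with $\epsilon_j=0$, the whole factor when $\epsilon_j=1$, and a point when $\epsilon_j=-1$. The product is Lagrangian.

For the converse, we first show that a Hodge-general factor $S$ of a variety of Kuga--Satake type has dimension $g\le2$. The Hodge group of $S$ is a quotient of that of some $\KS(T)$. The latter lies in $\operatorname{Spin}(T)$, so it has the same Lie algebra as the Hodge group of $T$. By Zarhin's theorem \cite{Zar}, the complexification of this Lie algebra is a product of orthogonal or of general linear Lie algebras. Such a product has $\mathfrak{sp}_{2g}$ as a quotient only if $g\le2$.

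Now apply Theorem~\ref{thm:structure}. Assign $\epsilon_j=1$ to the simple factors of $B$, and $\epsilon_j=-1$ to those of $B'$. The simple factors of the $A_i$ are surfaces and an even number of elliptic curves. Assign $0$ to the surfaces, and assign $1$ and $-1$ to equally many of the elliptic curves.
\end{proof}

\appendix

\section{Recollections on Clifford algebras}\label{app:cliff}

Let $(T,Q)$ be a quadratic space of dimension $m\geq2$. The first four facts are standard; see \cite[Chapters V and VI]{Lam}.

\begin{itemize}
\item[(A1)] If $Q(s)=1$, then $t\mapsto t\cdot s$ identifies the full Clifford algebra of $(s^\perp,-Q)$ with $C^+(T)$. This does not require $Q$ to be nondegenerate.

\item[(A2)] Let $T$ be nondegenerate over $\Q$. Then $C^+(T)$ has dimension $2^{m-1}$. For $m$ odd it is central simple. For $m$ even its centre is $\Q[z]/(z^2-\delta)$, where $\delta=(-1)^{m/2}\det Q$. It is then simple if $\delta$ is not a square, and a product of two isomorphic central simple algebras otherwise. In particular, all simple $C^+(T)$-modules have the same dimension, and this dimension is a power of two.

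\item[(A3)] The even Clifford algebra of a real form of signature $(2,5)$ is $M_4(\mathbb H)$.

\item[(A4)] We have $C^+(U\oplus T_4)\cong M_2(C^+(T_4))$. If $T_4$ is an anisotropic rational form of dimension four and signature $(1,3)$, then $C^+(T_4)$ is a division algebra. Indeed, it is a quaternion algebra over a quadratic field. By Hasse--Minkowski, $T_4$ is anisotropic over some $\Q_p$. There it is the norm form of the quaternion division algebra $D_p$, and $C^+(T_4)\otimes\Q_p\cong D_p\times D_p$. So $C^+(T_4)$ is not split.

\item[(A5)] (Lombardo \cite{Lom}; see also \cite[Theorem 9.2]{vG00} and \cite[\S 2]{FF}.) Let $T$ be a polarized Hodge structure of K3 type whose quadratic space is $U^{\oplus2}\oplus\langle a\rangle\oplus\langle b\rangle$, with $a,b<0$. Then $\KS(T)\sim B^4$, where $B$ is an abelian fourfold of Weil type for $\Q(\sqrt{-ab})$ with discriminant one.
\end{itemize}

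\section{Recollections from hyperk\"ahler geometry}\label{app:HK}

A hyperk\"ahler manifold here is a compact K\"ahler irreducible holomorphic symplectic manifold; see \cite{Huy} for background. We write $\Def(X)$ for the Kuranishi space, and identify the cohomology of each fibre $X_t$ with that of $X$. By the local Torelli theorem, the period map embeds $\Def(X)$ as an open subset of the quadric $q=0$ in $\PP H^2(X,\C)$.

For $0\ne\ell\in\NS(X)_\Q$, the locus $\Def(X,\ell)$ where $\ell$ stays of type $(1,1)$ is the smooth hypersurface cut out by $\ell^\perp$. For $X$ of OG6 type, its very general point $t$ satisfies $\NS(X_t)_\Q=\Q\ell$. The \emph{positive cone} is the component of $\{x\in H^{1,1}(X,\R):q(x)>0\}$ which contains the K\"ahler classes. Hodge isometries which are parallel transport operators preserve positive cones.

\begin{itemize}
\item[(B1)] (Voisin \cite{Voi}.) Let $M\subset X$ be a connected compact Lagrangian submanifold. For $t$ near $0$, it deforms to a Lagrangian submanifold of $X_t$ if and only if the period of $X_t$ lies in the kernel of $H^2(X,\C)\to H^2(M,\C)$.

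\item[(B2)] (The global Torelli theorem \cite{Ver13}, \cite[Theorem 1.3]{Mar11}.) Suppose that a parallel transport operator $H^2(X,\Z)\to H^2(X',\Z)$ is a Hodge isometry and takes some K\"ahler class to a K\"ahler class. Then it is induced by an isomorphism. Any bimeromorphic map between hyperk\"ahler manifolds induces a parallel transport operator which is a Hodge isometry \cite[\S 3]{Mar11}.

\item[(B3)] (Boucksom \cite{Bou}.) A class in the positive cone is K\"ahler if and only if it is positive on every rational curve.

\item[(B4)] (Mongardi--Rapagnetta \cite[Theorem 1.4, Corollary 1.3 and \S 7]{MR}.) Let $X$ be of OG6 type. Its monodromy group is $O^+(H^2(X,\Z))$. In particular, it contains every integral isometry in the identity component of $O(H^2(X,\R))$. If $\NS(X)$ contains a nonzero isotropic class, then $X$ is bimeromorphic to a hyperk\"ahler manifold with a Lagrangian fibration over $\PP^3$.

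\item[(B5)] A \emph{singular OG6-variety} $K$ is a locally trivial deformation of O'Grady's singular six-dimensional moduli space. If $K$ is projective, its singular locus is $\Sigma\cong B_K/{\pm1}$ for an abelian fourfold $B_K$. Every abelian fourfold of Weil type with discriminant one is isogenous to some such $B_K$ (Floccari--Fu \cite[Theorem 1.3]{FF}).

The blow-up $\pi:X\to K$ of $\Sigma$ is a hyperk\"ahler manifold of OG6 type. Its exceptional divisor $E$ is a $\PP^1$-bundle over the smooth locus of $\Sigma$. The fibres of $\pi$ over the $256$ singular points of $\Sigma$ are smooth quadric threefolds; see \cite{LS} and \cite[\S 2]{MRS}. These descriptions are local on $K$, so they persist under locally trivial deformation. Finally, $q(E)<0$ and there is an orthogonal decomposition $H^2(X,\Q)=\pi^*H^2(K,\Q)\oplus\Q E$; see \cite[\S 3]{FF}.
\end{itemize}

\end{document}
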